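\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\too}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Unramified cohomology of rationally connected varieties]{A note on the unramified cohomology\\ of rationally connected varieties}
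\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C25, 14E08, 14F20, 14M20, 14M22}

\begin{abstract}
The unramified cohomology with finite coefficients of a rationally connected complex variety is known to be finite in degrees $\leq 3$. We settle the finiteness problem in all the remaining degrees: these groups can be infinite in every degree $\geq 4$ and for every prime. We deduce this from a universality theorem. Every unramified class of degree $\geq 2$ on an arbitrary smooth projective variety, together with the whole ideal that it generates, is pulled back from a single rationally connected variety. In degrees $\geq 5$, we also construct unirational varieties with infinite unramified cohomology.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $k$ be an algebraically closed field of characteristic zero and $n\geq 2$ an integer. Varieties are assumed to be integral. Given a smooth projective $k$-variety $X$, its {\em unramified cohomology} $H^\ast_{\nr}(X,\bbZ/n)$ is the graded subring of the Galois cohomology ring $H^\ast(k(X),\bbZ/n)$ formed by the classes all of whose residues vanish; see \S\ref{sub:unramified}. It is a stable birational invariant which vanishes in positive degrees for projective spaces, and its main use is to distinguish rationally connected varieties from rational ones. Unirational varieties with non-zero unramified classes were found by Artin--Mumford \cite{AM} in degree $2$, by Colliot-Th\'el\`ene--Ojanguren \cite{CTO} in degree $3$, and by Peyre \cite{Peyre}, Asok \cite{Asok} and Schreieder \cite{Slopes} in higher degrees.

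For arbitrary complex varieties these groups can be infinite from degree $3$ onwards. This follows from the work of Schoen \cite{Schoen}, Rosenschon--Srinivas \cite{RS} and Totaro \cite{Totaro} on abelian threefolds, which builds on Bloch--Esnault \cite{BE}. Rationally connected varieties are much more constrained. Their unramified cohomology of positive degree is killed by an integer independent of $n$. It vanishes in degree $1$, and it is finite in degree $2$. It is also finite in degree $3$, where Colliot-Th\'el\`ene--Voisin \cite{CTV} identified it with the $n$-torsion of the defect of the integral Hodge conjecture in degree $4$. This leaves the following finiteness problem, which as far as we know was open in every degree $i \geq 4$: {\em is $H^i_{\nr}(X,\bbZ/n)$ finite when $X$ is rationally connected, or at least when $X$ is unirational?}

Our first result says that, above degree $1$, rationally connected varieties carry all the unramified classes that exist.

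\begin{theorem}[Universality]\label{thm:main}
Let $W$ be a smooth projective $k$-variety and $I\subset H^\ast_{\nr}(W,\bbZ/n)$ an ideal generated by finitely many homogeneous classes of positive degree. There exist a smooth projective rationally connected $k$-variety $X$ and a rational map $\iota\colon W\dashrightarrow X$ such that the image of
$$\iota^\ast\colon H^\ast_{\nr}(X,\bbZ/n)\too H^\ast_{\nr}(W,\bbZ/n)$$
contains every homogeneous element of $I$ of degree $\geq 2$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] Neither restriction can be removed. Non-zero classes of degree $1$ are never in the image, because $X$ is simply connected. If $W$ is a complex abelian threefold with $H^3_{\nr}(W,\bbZ/n)$ infinite, then no single $X$ accounts for all the classes of degree $3$.
\item[(ii)] The closest earlier result known to us is due to Bogomolov--Tschinkel \cite{BT}. Over the algebraic closure of a finite field, they obtain a given unramified class by pull-back from a quotient, by a finite abelian group, of an open subset of a product of projective spaces. Theorem \ref{thm:main} holds in characteristic zero, and it treats infinitely many classes with one variety.
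\end{itemize}
\end{remark}

\begin{example}[Brauer groups]
The group $H^2_{\nr}(W,\bbZ/n)=\Br(W)[n]$ is finite. Hence all of it, including the transcendental classes of abelian varieties and of K3 surfaces, is pulled back from a rationally connected variety.
\end{example}

A principal ideal of $H^\ast_{\nr}(W,\bbZ/n)$ need not be a finite group. By applying Theorem \ref{thm:main} to an ideal generated by one class of degree $1$, we answer the finiteness problem in the negative.

\begin{theorem}[Rationally connected varieties]\label{thm:RC}
For every prime $\ell$ and every $i\geq 4$, there exists a smooth projective rationally connected complex variety $X$ such that $H^i_{\nr}(X,\bbZ/\ell)$ is infinite.
\end{theorem}

By the results recalled above, the bound $i\geq 4$ is optimal. One degree higher, the examples can be made unirational.

\begin{theorem}[Unirational varieties]\label{thm:uni}
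For every prime $\ell$ and every $i\geq 5$, there exists a smooth projective unirational complex variety $X$ such that $H^i_{\nr}(X,\bbZ/\ell)$ is infinite.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] By the norm residue theorem, $H^i_{\nr}(X,\bbZ/\ell)$ injects into $H^i_{\nr}(X,\bbQ/\bbZ)$. So the latter groups are infinite as well.
\item[(ii)] We do not know whether $H^4_{\nr}(X,\bbZ/\ell)$ can be infinite for a unirational $X$. We have not tried to minimize the dimension of the examples.
\end{itemize}
\end{remark}

\begin{remark}[Methods]
To make a class unramified, we pass to a field over which it agrees with several other classes, one of which is visibly unramified at any given valuation. This mechanism is due to Colliot-Th\'el\`ene--Ojanguren \cite{CTO}. We implement it with norm equations, which handle infinitely many classes at once, and we then use a Weil restriction to replace the base $W$ by a projective space. The degeneration which keeps our classes distinct is due to Gabber \cite{Gabber}. It was used for products with an elliptic curve by Colliot-Th\'el\`ene \cite{CT-elliptic}, and a related degeneration underlies Schreieder's construction \cite{Griffiths} of infinite torsion in Griffiths groups.
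\end{remark}

\section{Preliminaries}

Throughout, we fix an isomorphism $\mu_n\simeq \bbZ/n$ over $k$. For a $k$-algebra $R$, we write $H^i(R):=H^i_{\text{\'et}}(\Spec R,\bbZ/n)$, and we omit the coefficients from $H^i_{\nr}$. The Kummer class of $f\in R^\times$ is denoted by $(f)\in H^1(R)$, and the {\em symbol} $(f_1,\ldots,f_i)$ is the cup product $(f_1)\cup\cdots\cup (f_i)$. By a {\em valuation} we mean a discrete valuation of rank one which is trivial on $k$.

\subsection{Unramified cohomology}\label{sub:unramified}
A general reference is \cite{CT}. Let $E/k$ be a finitely generated field. A class in $H^i(E)$ is {\em unramified at a valuation $v$} if its residue at $v$ vanishes or, equivalently, if it comes from $H^i(\cO_v)$. It is {\em unramified} if this holds for all $v$. Unramified classes are preserved by cup products, by restriction along inclusions of finitely generated fields, and by corestriction along finite extensions. If $V$ is a smooth projective variety, then $H^\ast_{\nr}(V)$ is the ring of unramified classes of $k(V)$.

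Let $\cO$ be the semi-local ring of a smooth quasi-projective $k$-variety at finitely many points, with fraction field $E$. By the Bloch--Ogus theorem \cite{BO,CTHK}, the map $H^i(\cO)\to H^i(E)$ is injective, and its image consists of the classes which are unramified at the primes of height one of $\cO$. In particular, an unramified class has a unique lift to $H^i(\cO)$.

Consequently, if $R$ is a local $k$-algebra, every point $x\in V(R)$ defines a ring homomorphism
$$x^\ast\colon H^\ast_{\nr}(V)\too H^\ast(R)\,.$$
One lifts a class to the local ring of $V$ at the image of the closed point, and pulls it back to $R$. By uniqueness of lifts, this is compatible with morphisms of smooth projective varieties and with all homomorphisms $R\to R'$ between local $k$-algebras, local or not. A rational map $\iota\colon W\dashrightarrow V$ is a point of $V(k(W))$. Since it extends to every valuation ring of $k(W)$, the map $\iota^\ast$ takes values in $H^\ast_{\nr}(W)$.

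We will also use that, for every field $F\supset k$, the map $H^\ast(F)\to H^\ast(F[[t]])$ is bijective and the map $H^\ast(F)\to H^\ast(F((t)))$ is injective.

\subsection{Symbols}\label{sub:symbols}
Let $L\supset k$ be a field. The norm residue theorem of Rost and Voevodsky \cite{Voevodsky} states that $H^\ast(L)$ is the quotient of the tensor algebra of the $\bbZ/n$-module $L^\times/L^{\times n}$ by the ideal generated by the Steinberg tensors $e\otimes(1-e)$, with $e\neq 0,1$. Kerz \cite[\S7]{Kerz} extended this to local rings containing an infinite field. We only need the following consequence of his result: if $\cO$ is a local ring of a smooth $k$-variety and $i\geq 1$, then every element of $H^i(\cO)$ is a sum of symbols of units of $\cO$.

\begin{lemma}\label{lem:kernel}
Let $F\supset k$ be a field, and set $L:=F(t)$, $L_0:=F((t))$ and $L_\infty:=F((t^{-1}))$. For $i\geq 1$, every element of the kernel of
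$$H^i(L)\too H^i(L_0)\oplus H^i(L_\infty)$$
is a finite sum of classes $(u)\cup\gamma$, where $\gamma\in H^{i-1}(L)$ and $u\in L^\times$ is an $n$-th power in both $L_0$ and $L_\infty$.
\end{lemma}

\begin{proof}
Let $A$, $A_0$, $A_\infty$ be the multiplicative groups of $L$, $L_0$, $L_\infty$ modulo $n$-th powers. The $n$-th powers are open in $L_0^\times$ and in $L_\infty^\times$. Hence, by weak approximation, the map $A\to A_0\oplus A_\infty$ is surjective. Let $N$ be its kernel, and $Q^\ast$ the quotient of $H^\ast(L)$ by the ideal generated by $N$. Since $H^\ast(L)$ is graded commutative, it suffices to prove that $Q^i\to H^i(L_0)\oplus H^i(L_\infty)$ is injective.

The ring $Q^\ast$ is the quotient of the tensor algebra of $A_0\oplus A_\infty$ by the ideal $J$ generated by the images of the Steinberg tensors of $L$. By weak approximation again, $J$ contains $e\otimes(1-e)$ for every pair $e=(e_0,e_\infty)\in L_0\times L_\infty$ with $e_0,e_\infty\neq 0,1$. We make two kinds of choices.

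First, let $e_\infty$ be an $n$-th power of positive valuation. Then $1-e_\infty$ is an $n$-th power too, so $J$ contains the Steinberg tensors of $L_0$. By symmetry, it contains those of $L_\infty$.

Second, given $a\in A_0$ and $b\in A_\infty$, choose $e_0$ of positive valuation in the class $a$, and $1-e_\infty$ of positive valuation in the class $b$. Then $1-e_0$ and $e_\infty$ are $n$-th powers, so $a\otimes b\in J$. Exchanging $e$ and $1-e$, we obtain $b\otimes a\in J$.

It follows that the natural map $A_0^{\otimes i}\oplus A_\infty^{\otimes i}\to Q^i$ is surjective and factors through $H^i(L_0)\oplus H^i(L_\infty)$. The resulting surjection onto $Q^i$ is a section of the map $Q^i\to H^i(L_0)\oplus H^i(L_\infty)$, which is therefore bijective.
\end{proof}

\subsection{Zero-cycles}
Every class of positive degree in Galois cohomology dies over some finite extension. For unramified classes, one extension works for all of them.

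\begin{lemma}\label{lem:splitting}
Let $W$ be a smooth projective $k$-variety with function field $F$. There exists a finite extension $F'/F$ such that the map $H^j_{\nr}(W)\to H^j(F')$ is zero for every $j\geq 1$.
\end{lemma}

\begin{proof}
Let $\eta\in W(F)$ be the generic point and let $w\in W(k)$. Over an algebraically closed field, the Chow group of zero-cycles of degree zero is a sum of images of Jacobians, and hence is divisible. So there exist a finite extension $F'/F$ and $z\in \CH_0(W_{F'})$ with $[\eta]-[w]=nz$. Recall from \cite[\S2]{Merkurjev} that the formula $\langle x,\xi\rangle:=\cores_{F'(x)/F'}(x^\ast\xi)$, for closed points $x$, defines a bilinear pairing
$$\CH_0(W_{F'})\times H^j_{\nr}(W)\too H^j(F')\,.$$
The target is killed by $n$. Thus $\xi_{F'}=\langle \eta,\xi\rangle=\langle w,\xi\rangle$, and the last class comes from $H^j(k)=0$.
\end{proof}

\subsection{Weil restriction}
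We will use the theorem of Graber--Harris--Starr \cite[Cor.~1.3]{GHS}: a variety which dominates a rationally connected variety, with rationally connected general fiber, is rationally connected.

\begin{proposition}\label{prop:Weil}
Let $V\to W$ be a dominant morphism of smooth projective $k$-varieties and $F:=k(W)$. Assume that the generic fiber $V_F$ is geometrically integral and geometrically rationally connected, and let $\sigma\in V_F(F)$. There exist a smooth projective rationally connected $k$-variety $X$ and a homomorphism of graded groups $\tau\colon H^\ast_{\nr}(V)\to H^\ast_{\nr}(X)$ with the following property. For every field $E\supset F$ and every $x\in V_F(E)$, there is a point $\widetilde{x}\in X(E)$ such that
\begin{equation}\label{eq:Weil}
\widetilde{x}^\ast\tau(\beta)=x^\ast\beta\qquad\text{for all }\beta\in H^\ast_{\nr}(V)\text{ with }\sigma^\ast\beta=0\,.
\end{equation}
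If $V_F$ is unirational over $F$, then $X$ is unirational.
\end{proposition}

\begin{proof}
Write $F$ as a finite extension of $F_0:=k(\bbP^d)$, and let $P:=\Res_{F/F_0}(V_F)$. Over an algebraic closure of $F_0$, this is a product of conjugates of $V_F$. So $P$ is smooth, projective, geometrically integral and geometrically rationally connected. By resolution of singularities, $P$ is the generic fiber of a morphism $X\to\bbP^d$ with $X$ smooth projective, and $X$ is rationally connected by \cite{GHS}. A dominant rational map $\bbA^N_F\dashrightarrow V_F$ induces a dominant rational map from the affine space $\Res_{F/F_0}(\bbA^N_F)$ to $P$. This proves the last assertion.

Let $P_F:=P\times_{F_0}F$, and let $p\colon P_F\to V_F$ be the tautological morphism, which is dominant. For $\beta\in H^\ast_{\nr}(V)$, set
$$\tau(\beta):=\cores_{F(P_F)/F_0(P)}(p^\ast\beta)\,.$$
This is an unramified class of the field $F_0(P)=k(X)$.

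Let $E$ and $x$ be given. Regard $E\otimes_{F_0}F$ as an $F$-algebra through the second factor. It is a product of fields $E\times E_1\times\cdots\times E_r$, where the first projection is the multiplication map. We define
$$\widetilde{x}:=(x,\sigma,\ldots,\sigma)\in V_F(E)\times V_F(E_1)\times\cdots\times V_F(E_r)=P(E)\subset X(E)\,.$$
Let $\cO$ be the local ring of $P$ at the image of $\widetilde{x}$. The ring $\cO\otimes_{F_0}F$ is finite \'etale over $\cO$, and it is a semi-local ring of a smooth quasi-projective $k$-variety. By \S\ref{sub:unramified}, the class $p^\ast\beta$ lifts to a class $b\in H^\ast(\cO\otimes_{F_0}F)$. The trace of $b$ is the lift of $\tau(\beta)$ to $H^\ast(\cO)$. By uniqueness of lifts, the restrictions of $b$ to $E$ and to $E_m$ are $x^\ast\beta$ and $(\sigma^\ast\beta)_{E_m}$, respectively. Since the trace along a finite \'etale morphism commutes with base change, we obtain
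$$\widetilde{x}^\ast\tau(\beta)=x^\ast\beta+\sum_{m=1}^r\cores_{E_m/E}\big((\sigma^\ast\beta)_{E_m}\big)\,.$$
This implies \eqref{eq:Weil}.
\end{proof}

\subsection{Puiseux series}\label{sub:Puiseux}
For a field $\kappa$, let $\kappa\{\!\{q\}\!\}:=\bigcup_{m\geq 1}\kappa((q^{1/m}))$. Let $Y$ be a smooth projective complex variety and $\xi_1,\xi_2,\ldots\in H^j_{\nr}(Y)$ a sequence of pairwise distinct classes. Choose a countable algebraically closed subfield $k_0\subset\bbC$ and a model $Y_0$ of $Y$ over $k_0$ such that all the $\xi_m$ come from $H^j(k_0(Y_0))$. The fields $\bbC$ and $k_0\{\!\{q\}\!\}$ are algebraically closed and have the same transcendence degree over $k_0$. We fix a $k_0$-isomorphism between them, so that $q$ becomes a complex number.

Given variables $u_1,\ldots,u_r$, set $\kappa:=k_0(Y_0)(u_1,\ldots,u_r)$ and $\Omega:=\kappa\{\!\{q\}\!\}$. This field has the following properties:
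\begin{itemize}
\item[(a)] It contains $\bbC(Y)(u_1,\ldots,u_r)$. In particular, the generic point of $Y$ defines a point $\eta\in Y(\Omega)$.
\item[(b)] Every series in $\Omega$ with leading term $1$ is an $n$-th power.
\item[(c)] The classes $(u_1,\ldots,u_r)\cup\eta^\ast\xi_m\in H^{r+j}(\Omega)$ are pairwise distinct.
\end{itemize}
Indeed, by comparing coefficients one sees that $\kappa$ and $k_0\{\!\{q\}\!\}$ are linearly disjoint over $k_0$, which gives (a). Item (b) is Hensel's lemma. For (c), taking successive residues shows that cup product with $(u_1,\ldots,u_r)$ embeds $H^j(k_0(Y_0))$ into $H^{r+j}(\kappa)$. The latter group embeds into each $H^{r+j}(\kappa((q^{1/m})))$, and hence into their colimit $H^{r+j}(\Omega)$.

\section{Proof of Theorem \ref{thm:main}}

A product of rationally connected varieties is rationally connected. So we may assume that $I$ is generated by a single class $\alpha\in H^i_{\nr}(W)$, with $i\geq 1$. We have to realize all the products
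\begin{equation}\label{eq:products}
\alpha\cup\xi\,,\qquad \xi\in H^j_{\nr}(W)\,,\qquad i+j\geq 2\,.
\end{equation}
Let $F:=k(W)$, and let $L=F(t)$, $L_0$ and $L_\infty$ be as in Lemma \ref{lem:kernel}.

\subsection*{Step 1: interpolation between $\alpha$ and $0$}
By \S\ref{sub:unramified}--\ref{sub:symbols}, for every point $w\in W$ the class $\alpha\in H^i(F)$ is a sum of symbols whose entries are units at $w$. These entries are then units in a neighborhood of $w$. Since $W$ is quasi-compact, we obtain finitely many expressions
\begin{equation}\label{eq:expressions}
\alpha=\sum_{m}(f_{s,m,1},\ldots,f_{s,m,i})\,,\qquad s\in S\,,
\end{equation}
such that at each point of $W$ one of them has only units as entries. Let $\Phi\subset F^\times$ be the finite set of all the entries, and let $C\subset k^\times$ be a set with $|\Phi|+2$ elements. For $c\in C$, $f\in\Phi$ and $s\in S$, define
$$\varphi_c(f):=\frac{t+cf}{t+c}\in L^\times\,,\qquad a_{s,c}:=\sum_m\big(\varphi_c(f_{s,m,1}),\ldots,\varphi_c(f_{s,m,i})\big)\in H^i(L)\,.$$
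The function $\varphi_c(f)$ takes the value $f$ at $t=0$ and the value $1$ at $t=\infty$. By Hensel's lemma, we have therefore
\begin{equation}\label{eq:ends}
(a_{s,c})_{L_0}=\alpha_{L_0}\qquad\text{and}\qquad (a_{s,c})_{L_\infty}=0\,.
\end{equation}

We claim that {\em for every valuation $v$ of $L$, one of the classes $a_{s,c}$ is a sum of symbols of $v$-units.} The restriction of $v$ to $F$, which may be trivial, has a center on $W$. So we can choose $s$ such that all the entries $f$ of the $s$-th expression \eqref{eq:expressions} are $v$-units. If $v(t)\neq 0$, then $t+cf$ and $t+c$ both have valuation $\min(v(t),0)$, and any $c$ will do. If $v(t)=0$, we need $\overline{t}+c\overline{f}\neq 0$ and $\overline{t}+c\neq 0$ in the residue field of $v$. These conditions exclude at most $|\Phi|+1$ values of $c$, which proves the claim.

\subsection*{Step 2: norm equations}
Let $a$ be one of the classes $a_{s,c}$. By \eqref{eq:ends} and Lemma \ref{lem:kernel}, there exist $u_1,\ldots,u_M\in L^\times$, which are $n$-th powers in $L_0$ and in $L_\infty$, and classes $\gamma_1,\ldots,\gamma_M\in H^{i-1}(L)$, such that each difference $a_{s,c}-a$ is a sum of some of the classes $(u_m)\cup\gamma_m$. Choose a finite extension $L'/L$ which contains the field $F'$ of Lemma \ref{lem:splitting} and which, if $i\geq 2$, kills all the $\gamma_m$. For every $\xi$ as in \eqref{eq:products} we have $i\geq 2$ or $j\geq 1$. Hence
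\begin{equation}\label{eq:killed}
(\gamma_m\cup\xi)_{L'}=0\,,\qquad 1\leq m\leq M\,.
\end{equation}

Consider the $L$-variety $Z\subset(\Res_{L'/L}(\bbG_m)\times\bbG_m)^M$ defined by the equations
$$N_{L'/L}(z_m)\,y_m^n=u_m\,,\qquad 1\leq m\leq M\,.$$
Over an algebraic closure of $L$, each norm becomes a product of coordinates, and the corresponding equation can be solved for one of them. So $Z$ is geometrically isomorphic to a torus; in particular, it is smooth and geometrically integral. Taking $z_m=1$, we see that $Z(L_0)$ and $Z(L_\infty)$ are non-empty.

Let $E:=L(Z)$ and $E':=E\otimes_LL'$. In $H^1(E)$, we have $(u_m)=\cores_{E'/E}(z_m)$. The projection formula and \eqref{eq:killed} give
$$(u_m)\cup\gamma_m\cup\xi=\cores_{E'/E}\big((z_m)\cup(\gamma_m\cup\xi)_{E'}\big)=0\,.$$
Consequently, the class $\beta_\xi:=(a\cup\xi)_E$ satisfies
\begin{equation}\label{eq:agree}
\beta_\xi=(a_{s,c}\cup\xi)_E\qquad\text{for all }(s,c)\in S\times C\,.
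\end{equation}
Let $v$ be a valuation of $E$. Its restriction to $L$ is trivial or is a valuation. By Step 1, some $(a_{s,c})_E$ is unramified at $v$. The class $\xi_E$ is unramified as well. We conclude from \eqref{eq:agree} that {\em $\beta_\xi$ is unramified for every $\xi$ as in \eqref{eq:products}.} Note that the field $E$ does not depend on $\xi$.

\subsection*{Step 3: two sections}
By resolution of singularities, there exists a smooth projective $k$-variety $V$ with a morphism $V\to W\times\bbP^1$ whose generic fiber contains $Z$ as a dense open subset. Thus $\beta_\xi\in H^{i+j}_{\nr}(V)$. The generic fiber $V_F$ of $V\to W$ maps onto $\bbP^1_F$ with geometrically rational generic fiber. So it is geometrically integral and, by \cite{GHS}, geometrically rationally connected.

Choose $z\in Z(L_0)$. On the local rings of $Z$, the lift of $\beta_\xi$ is the image of $a\cup\xi\in H^\ast(L)$. By \eqref{eq:ends}, we have therefore $z^\ast\beta_\xi=(\alpha\cup\xi)_{L_0}$. Since $V_F$ is proper, $z$ extends to a point $\overline{z}\in V_F(F[[t]])$. Let $\sigma_0\in V_F(F)$ be its reduction modulo $t$. Under the isomorphism $H^\ast(F[[t]])\simeq H^\ast(F)$, the class $\overline{z}^\ast\beta_\xi$ corresponds to $\sigma_0^\ast\beta_\xi$, and its image in $H^\ast(L_0)$ is $z^\ast\beta_\xi$. As $H^\ast(F)\to H^\ast(L_0)$ is injective, this determines $\sigma_0^\ast\beta_\xi$. The same argument applies to a point of $Z(L_\infty)$. We obtain points $\sigma_0,\sigma_\infty\in V_F(F)$, independent of $\xi$, such that
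$$\sigma_0^\ast\beta_\xi=\alpha\cup\xi\qquad\text{and}\qquad\sigma_\infty^\ast\beta_\xi=0\,.$$

Finally, apply Proposition \ref{prop:Weil} with $\sigma:=\sigma_\infty$ and $x:=\sigma_0$. It provides a smooth projective rationally connected variety $X$ and a point $\widetilde{x}\in X(F)$, that is, a rational map $\iota\colon W\dashrightarrow X$. By \eqref{eq:Weil}, we have $\iota^\ast\tau(\beta_\xi)=\alpha\cup\xi$ for every $\xi$ as in \eqref{eq:products}. This proves the theorem.

\section{Proof of Theorem \ref{thm:RC}}

From now on, $k=\bbC$ and $n=\ell$. The following lemma is a form of Gabber's degeneration argument \cite{Gabber}.

\begin{lemma}\label{lem:Gabber}
Let $Y$ be a smooth projective complex variety with $H^j_{\nr}(Y)$ infinite. There exist an elliptic curve $B$ and a class $\alpha\in H^1_{\nr}(B)$ such that the external products $\alpha\times\xi$, with $\xi\in H^j_{\nr}(Y)$, form an infinite subgroup of $H^{j+1}_{\nr}(B\times Y)$.
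\end{lemma}

\begin{proof}
Choose pairwise distinct classes $\xi_m\in H^j_{\nr}(Y)$, and apply \S\ref{sub:Puiseux} with one variable $u$. Let $B$ be the Tate curve $\bbG_m/q^{\bbZ}$ over $k_0\{\!\{q\}\!\}\simeq\bbC$; see \cite{Tate}. The map $z\mapsto z^n$ induces an isogeny $\bbG_m/(q^{1/n})^{\bbZ}\to B$ with kernel $\mu_n$. Let $\alpha$ be the class of this torsor. The element $u\in\Omega^\times$ defines a point $b\in B(\Omega)$, and the fiber of the isogeny over $b$ is the $\mu_n$-torsor of $n$-th roots of $u$. So $b^\ast\alpha=(u)$. The pull-backs of the classes $\alpha\times\xi_m$ along $(b,\eta)\in(B\times Y)(\Omega)$ are therefore the classes $(u)\cup\eta^\ast\xi_m$. These are pairwise distinct by \S\ref{sub:Puiseux}(c).
\end{proof}

Let $A$ be a very general principally polarized complex abelian threefold. Totaro \cite{Totaro} proved that $\CH^2(A)/\ell$ is infinite for every prime $\ell$. The Bloch--Ogus exact sequence \cite{BO}
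$$H^3_{\nr}(A)\too\CH^2(A)/\ell\too H^4_{\text{\'et}}(A,\bbZ/\ell)\,,$$
whose last term is finite, shows that $H^3_{\nr}(A)$ is infinite. Starting from $Y_3:=A$ and applying Lemma \ref{lem:Gabber} repeatedly, we obtain for every $j\geq 3$ a smooth projective complex variety $Y_j$ with $H^j_{\nr}(Y_j)$ infinite.

Given $i\geq 4$, let $B$ and $\alpha$ be the curve and the class attached to $Y_{i-1}$ by Lemma \ref{lem:Gabber}. Set $W:=B\times Y_{i-1}$, and let $I\subset H^\ast_{\nr}(W)$ be the ideal generated by the pull-back of $\alpha$. Its component of degree $i$ is infinite. By Theorem \ref{thm:main}, this component lies in the image of $H^i_{\nr}(X)$ for some smooth projective rationally connected variety $X$. Hence $H^i_{\nr}(X)$ is infinite.

\section{Proof of Theorem \ref{thm:uni}}

Given $i\geq 5$, let $Y:=Y_{i-2}$ be as in the preceding section, and choose pairwise distinct classes $\xi_m\in H^{i-2}_{\nr}(Y)$. Apply \S\ref{sub:Puiseux} with two variables $x$ and $y$. This gives $q\in\bbC^\times$ and a field $\Omega$ containing $\bbC(Y)(x,y)$. We first construct a unirational variety $U$ with a class of degree $2$, which takes the place of the elliptic curve of Lemma \ref{lem:Gabber}.

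In the field $K:=\bbC(x,y)$, consider the elements
$$h:=\frac{x}{(1+x)^2}\,,\qquad y_b:=\frac{y+bq}{1+bqy}\,,\qquad g_{a,b}:=\frac{aq+hy_b}{aq+h}\,,\qquad a,b\in\{1,2,3\}\,.$$
We claim that {\em for every valuation $v$ of $K$, one of the nine symbols $(x,g_{a,b})$ is unramified at $v$.} Recall that $v(q)=0$. If $v(y)\neq 0$, then every $y_b$ is a $v$-unit. If $v(y)=0$, this fails for at most two values of $b$. So we can fix $b$ such that $y_b$ is a $v$-unit. In the same way, distinguishing the cases $v(h)\neq 0$ and $v(h)=0$, we can fix $a$ such that $g_{a,b}$ is a $v$-unit. If $v(x)=0$, then $(x,g_{a,b})$ is a symbol of units. If $v(x)\neq 0$, then $v(h)=|v(x)|>0$, so $g_{a,b}$ reduces to $1$ and the residue of $(x,g_{a,b})$ vanishes. This proves the claim.

Let $K':=K(x^{1/n})$, and let $Z\subset\Res_{K'/K}(\bbG_m)^8$ be the smooth geometrically integral $K$-variety defined by the equations
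$$N_{K'/K}(z_{a,b})=g_{a,b}/g_{1,1}\,,\qquad (a,b)\neq(1,1)\,.$$
Choose a smooth projective complex variety $U$ with a morphism $U\to\bbP^2$ whose generic fiber contains $Z$ as a dense open subset. Over $K'$ the norms become products of coordinates, so $Z_{K'}$ is rational over $K'$. Since $K'=\bbC(x^{1/n},y)$ is purely transcendental over $\bbC$, the variety $U$ is unirational.

Over $\bbC(U)$, the ratios $g_{a,b}/g_{1,1}$ are norms from an extension which kills $(x)$. By the projection formula, the nine symbols $(x,g_{a,b})$ have the same image $\alpha\in H^2(\bbC(U))$. The claim then shows that $\alpha\in H^2_{\nr}(U)$.

In $\Omega$, each $g_{a,b}/y$ is a series in $q$ with leading term $1$, and hence is an $n$-th power by \S\ref{sub:Puiseux}(b). Since $[K':K]=n$, all $n$-th powers are norms, so there exists a point $z\in Z(\Omega)$. It satisfies
$$z^\ast\alpha=(x,g_{1,1})_\Omega=(x,y)_\Omega\,.$$
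Set $V:=U\times Y$ and $\beta_m:=\alpha\times\xi_m\in H^i_{\nr}(V)$. The pull-backs of the $\beta_m$ along the point $(z,\eta)\in V(\Omega)$ are the classes $(x,y)\cup\eta^\ast\xi_m$, which are pairwise distinct by \S\ref{sub:Puiseux}(c).

We now apply Proposition \ref{prop:Weil} to the projection $V\to Y$. Its generic fiber is unirational over $F=\bbC(Y)$. For $\sigma$ we take the section defined by any point of $U(\bbC)$. Since $H^2(\bbC)=0$, we have $\sigma^\ast\beta_m=0$ for all $m$. We obtain a smooth projective unirational variety $X$ and classes $\tau(\beta_m)\in H^i_{\nr}(X)$. By \eqref{eq:Weil}, applied to the point $(z,\eta)\in V_F(\Omega)$, these classes are pairwise distinct. Hence $H^i_{\nr}(X)$ is infinite.

\begin{thebibliography}{99}

\bibitem{AM} M.~Artin and D.~Mumford, {\em Some elementary examples of unirational varieties which are not rational}. Proc. London Math. Soc. (3) {\bf 25} (1972), 75--95.

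\bibitem{Asok} A.~Asok, {\em Rationality problems and conjectures of Milnor and Bloch--Kato}. Compos. Math. {\bf 149} (2013), 1312--1326.

\bibitem{BE} S.~Bloch and H.~Esnault, {\em The coniveau filtration and non-divisibility for algebraic cycles}. Math. Ann. {\bf 304} (1996), 303--314.

\bibitem{BO} S.~Bloch and A.~Ogus, {\em Gersten's conjecture and the homology of schemes}. Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 7} (1974), 181--201.

\bibitem{BT} F.~Bogomolov and Yu.~Tschinkel, {\em Universal spaces for unramified Galois cohomology}. In: Brauer groups and obstruction problems, Progr. Math. {\bf 320}, Birkh\"auser, 2017, 57--86.

\bibitem{CT} J.-L.~Colliot-Th\'el\`ene, {\em Birational invariants, purity and the Gersten conjecture}. Proc. Sympos. Pure Math. {\bf 58}, Part 1, Amer. Math. Soc., 1995, 1--64.

\bibitem{CT-elliptic} J.-L.~Colliot-Th\'el\`ene, {\em Cohomologie non ramifi\'ee dans le produit avec une courbe elliptique}. Manuscripta Math. {\bf 160} (2019), 561--565.

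\bibitem{CTHK} J.-L.~Colliot-Th\'el\`ene, R.~Hoobler and B.~Kahn, {\em The Bloch--Ogus--Gabber theorem}. Fields Inst. Commun. {\bf 16}, Amer. Math. Soc., 1997, 31--94.

\bibitem{CTO} J.-L.~Colliot-Th\'el\`ene and M.~Ojanguren, {\em Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}. Invent. Math. {\bf 97} (1989), 141--158.

\bibitem{CTV} J.-L.~Colliot-Th\'el\`ene and C.~Voisin, {\em Cohomologie non ramifi\'ee et conjecture de Hodge enti\`ere}. Duke Math. J. {\bf 161} (2012), 735--801.

\bibitem{Gabber} O.~Gabber, appendix to J.-L.~Colliot-Th\'el\`ene, {\em Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees}. Enseign. Math. (2) {\bf 48} (2002), 127--146.

\bibitem{GHS} T.~Graber, J.~Harris and J.~Starr, {\em Families of rationally connected varieties}. J. Amer. Math. Soc. {\bf 16} (2003), 57--67.

\bibitem{Kerz} M.~Kerz, {\em The Gersten conjecture for Milnor $K$-theory}. Invent. Math. {\bf 175} (2009), 1--33.

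\bibitem{Merkurjev} A.~Merkurjev, {\em Unramified elements in cycle modules}. J. Lond. Math. Soc. (2) {\bf 78} (2008), 51--64.

\bibitem{Peyre} E.~Peyre, {\em Unramified cohomology and rationality problems}. Math. Ann. {\bf 296} (1993), 247--268.

\bibitem{RS} A.~Rosenschon and V.~Srinivas, {\em The Griffiths group of the generic abelian $3$-fold}. In: Cycles, motives and Shimura varieties, Tata Inst. Fund. Res., 2010, 449--467.

\bibitem{Schoen} C.~Schoen, {\em Complex varieties for which the Chow group mod $n$ is not finite}. J. Algebraic Geom. {\bf 11} (2002), 41--100.

\bibitem{Slopes} S.~Schreieder, {\em Stably irrational hypersurfaces of small slopes}. J. Amer. Math. Soc. {\bf 32} (2019), 1171--1199.

\bibitem{Griffiths} S.~Schreieder, {\em Infinite torsion in Griffiths groups}. J. Eur. Math. Soc. {\bf 27} (2025).

\bibitem{Tate} J.~Tate, {\em A review of non-Archimedean elliptic functions}. In: Elliptic curves, modular forms, and Fermat's last theorem, Int. Press, 1995, 162--184.

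\bibitem{Totaro} B.~Totaro, {\em Complex varieties with infinite Chow groups modulo $2$}. Ann. of Math. (2) {\bf 183} (2016), 363--375.

\bibitem{Voevodsky} V.~Voevodsky, {\em On motivic cohomology with $\bbZ/l$-coefficients}. Ann. of Math. (2) {\bf 174} (2011), 401--438.

\end{thebibliography}

\end{document}
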